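\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsthm,amssymb,amsmath,times}
\usepackage[noadjust]{cite}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\ff}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\MI}{\mathrm{I}}

\begin{document}
\title{Repairing Reed-Solomon codes over prime fields: A tight bound for any constant rate and any number of erasures}
\author{Claude}
\date{Autonomous unpublished manuscript}
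\maketitle

\begin{abstract}
Over suitable extension fields, failed nodes of a Reed-Solomon (RS) code can be repaired from a small fraction of the stored data. The schemes that do this use subfields. Over a prime field any saving has to come from nonlinear operations, and it is natural to ask how large it can be.

We prove that repairing an RS code of length $n$ and any constant rate over a prime field $\ff_p$ requires $\Omega(n\log n)$ bits. The bound holds for every set of evaluation points, any number of erasures, and arbitrary nonlinear schemes. Thus, if $p$ is polynomial in $n$, downloading the entire file is optimal up to a constant factor. The restriction on $p$ in this conclusion is necessary. The bound follows from an asymptotic formula for the number of codewords in an arbitrary product of sets of density at least $n^{-c}$. The same formula shows that Shamir's secret sharing with any constant threshold rate tolerates the leakage of $\Omega(\log n)$ bits from every share, which is the best possible order.
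\end{abstract}

\section{Introduction}

\subsection{Repair bandwidth and the cut-set bound}
In a distributed storage system, a file of $k$ symbols of a finite field $F$ is encoded into $n$ symbols, which are placed on different nodes. If the code is Maximum Distance Separable (MDS), any $k$ nodes determine the file. When some nodes fail, their contents must be rebuilt from messages sent by the remaining nodes, and one would like these messages to be short. Since we allow nonlinear operations, we measure their length in bits. We write $[n]:=\{1,\dots,n\}$.

\begin{definition}[Repair bandwidth]
Let $\cC\subseteq F^n$ be an $(n,k)$ MDS code, and let $\cF,\cR\subseteq[n]$ be disjoint sets of failed nodes and helper nodes, with $\cF\ne\emptyset$ and $|\cR|\ge k$. A \emph{repair scheme} consists of arbitrary maps $\mu_j:F\to\{0,1\}^{b_j}$, $j\in\cR$, such that for $x\in\cC$ the messages $(\mu_j(x_j))_{j\in\cR}$ determine $(x_i)_{i\in\cF}$. The smallest value of $\sum_j b_j$ is denoted by $N(\cC,\cF,\cR)$.
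\end{definition}

The trivial scheme downloads $k$ entire nodes and uses $k\lceil\log_2|F|\rceil$ bits. The standard lower bound is as follows.

\begin{theorem}[Cut-set bound \cite{Dimakis10,Cadambe13}]
If $|\cF|=h\le k$ and $|\cR|=d$, then
\begin{equation}\label{eq:cutset}
N(\cC,\cF,\cR)\ge \frac{hd}{h+d-k}\log_2|F|.
\end{equation}
\end{theorem}

For a fixed rate $k/n\in(0,1)$, one erasure and $n-1$ helpers, these two estimates differ by a factor of order $n$.

\subsection{Repairing Reed-Solomon codes over prime fields}
Guruswami and Wootters \cite{GW} discovered that RS codes can do much better than the trivial scheme. In particular, full-length codes of constant rate in characteristic $2$ can be repaired with $O(n)$ bits, while the file has $\Theta(n\log n)$ bits. Ye and Barg \cite{YB16} approached the bound \eqref{eq:cutset} asymptotically, Tamo, Ye and Barg \cite{TYB} attained it for one erasure, and Ye and Barg \cite{YB17} attained it for all $h$ and $d$ with a single code. These codes require extensions of very large degree. The smallest degree for which \eqref{eq:cutset} can be attained is studied in \cite{TYB,FQXF}, and a tradeoff between degree and bandwidth is given in \cite{GJ}.

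All these schemes are linear over a subfield, and so they say nothing about prime fields. The question of what nonlinear schemes can achieve was raised in \cite{GW}. Con and Tamo \cite{CT} found nonlinear schemes that approach \eqref{eq:cutset} when the prime is very large compared to $n$. Con, Shutty, Tamo and Wootters \cite{CSTW} repaired certain low-rate codes with a constant number of bits per helper, and asked how large the rate can be in such a scheme.

Impossibility results have come mostly from cryptography, because a repair scheme is a local leakage attack on Shamir's secret sharing. Benhamouda, Degwekar, Ishai and Rabin \cite{BDIR} showed that over prime fields one bit from each share reveals almost nothing if the rate is close to $1$, and conjectured the same for every constant rate. Klein and Komargodski \cite{KK} reached rate $0.69$. Nguyen \cite{Nguyen} and Sun and Wootters \cite{SW} went slightly below $1/2$, and Zhang, Wang and Kong \cite{ZWK} reached $0.489$. The repair problem calls for more than the one-bit statement: to compare with the trivial scheme, one must rule out a \emph{logarithmic} number of bits per node. This was done in \cite{Nguyen} for rates above $1/2$.

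In this paper we obtain the logarithmic bound at every constant rate. For every $R>0$, every RS code of length $n$ and rate at least $R$ over a prime field $\ff_p$ satisfies
\begin{equation}\label{eq:intro}
N(\cC,\cF,\cR)=\Omega_R(n\log n)
\end{equation}
for all $\cF$ and $\cR$ (Theorem~\ref{thm:repair}). If $p\le n^{O(1)}$, and in particular for full-length codes, the trivial scheme is therefore optimal up to a constant factor. This is the exact range in which such a conclusion holds for all codes: if $\log p/\log n\to\infty$, some codes of any fixed rate below $1$ can be repaired with $o(k\log p)$ bits (Proposition~\ref{prop:large}).

We derive \eqref{eq:intro} from a counting formula, which is our main result (Theorem~\ref{thm:count}). If $A_1,\dots,A_n\subseteq\ff_p$ are arbitrary sets of size at least $p/K$, where $2\le K\le n^{c}$ and $c=c(R)>0$, then
$$
|\cC\cap(A_1\times\dots\times A_n)|=\big(1\pm e^{-cn/K^2}\big)\,p^{k-n}\prod_{j=1}^n|A_j|.
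$$
It follows that Shamir's scheme withstands $\Omega(\log n)$ bits of leakage per share at every constant rate (Corollary~\ref{cor:leak}). This strengthens the statement conjectured in \cite{BDIR} from one bit to the optimal order. The formula also shows that every instance of the Optimal Polynomial Intersection problem \cite{SWopi} with constant rate and lists of density $n^{-c}$ has a perfect solution. The constant $c(R)$ given by the proof is small, and we do not try to optimize it.

The proof uses several earlier ideas. List recovery of the dual code has already been applied to leakage; see \cite{ZWK} and the works it refines. Our list recovery bound adapts the hidden-derivative method of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}, developed further by Jeronimo \cite{Jeronimo}, to rational functions and lists of polynomial size. The analytic part uses uniformity norms and the additive quadruple argument of Gowers \cite{Gowers}, a decomposition of Gowers and Wolf \cite{GowersWolf}, and a downward induction in the spirit of Peluse's degree lowering \cite{Peluse}. The main new ingredient is a linearity theorem for coordinatewise maps from an RS code to its dual, which keeps all the losses polynomial.

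\subsection{Organization of the paper}
Section~\ref{sect:lin} proves the linearity theorem. It concerns functions of one variable and shows the central idea in its simplest form. Section~\ref{sect:count} extends it to several variables and proves the counting formula. Section~\ref{sect:repair} gives the consequences for repair and leakage. Two algebraic propositions and the construction for large primes are in the appendices.

\section{Coordinatewise maps from a code to its dual}\label{sect:lin}

\subsection{Some definitions}
From now on $F=\ff_p$ with $p$ prime, and $\alpha_1,\dots,\alpha_n\in F$ are distinct, so $p\ge n$. Let $\cP_k$ be the space of polynomials of degree less than $k$. The RS code and its dual are
$$
\cC=\{(f(\alpha_j))_{j}:f\in\cP_k\},\qquad
\cC^\perp=\{(w_jf(\alpha_j))_{j}:f\in\cP_{n-k}\},
$$
where $w_j=\prod_{i\ne j}(\alpha_j-\alpha_i)^{-1}$. We identify $\cC$ with $\cP_k$. Any $k$ coordinates of a uniformly random codeword are independent and uniform.

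\emph{Conventions.} We always assume that $k\ge Rn$. The positive reals $R,\delta,\epsilon$ and the integers $r,s,\nu$ are fixed parameters. Constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on the fixed parameters, and never on $p$ or the $\alpha_j$. Every statement involving $K$ is asserted for sufficiently large $n$ and
$$
2\le K\le n^c,
$$
where $c>0$ is sufficiently small in terms of the fixed parameters. By decreasing $c$, we may replace $K$ with $K^{O(1)}$ a bounded number of times.

We use the following three facts about RS codes. For $z=(z^1,\dots,z^r)\in\cC^r$, write $z_j=(z^1_j,\dots,z^r_j)\in F^r$.

\smallskip
(F1) \emph{Cosets.} If $f=f_0+Bf_1$, where $f_0,B$ are fixed and $f_1$ is uniform in $\cP_{k'}$, then $f(\alpha_j)$ is constant when $B(\alpha_j)=0$, and is an invertible affine function of $f_1(\alpha_j)$ otherwise. An average over such a coset is thus an average over an RS code of dimension $k'$. Conditioning on the values of some coordinates is a special case.

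(F2) \emph{Sparse sets.} Let $\epsilon\le R/3$, $I\subseteq[n]$, and $Y_j\subseteq F^r$ for $j\in I$. Suppose that with probability at least $K^{-n}$ over $z\in\cC^r$ we have $z_j\in Y_j$ for all but $\epsilon n$ indices $j\in I$. Then at most $2\epsilon n$ of the sets $Y_j$ have density less than $(2K)^{-1/\epsilon}$. Indeed, among any $\lfloor 2\epsilon n\rfloor+1\le k$ such sets, more than $\epsilon n$ are hit with probability less than $2^n(2K)^{-n}$.

(F3) \emph{List recovery.} Given lists $\Gamma_j\subseteq F$ of size at most $n^{R/400}$, at most $e^{\sqrt n}$ words $y\in\cC^\perp$ satisfy $y_j\in\Gamma_j$ for all but $Rn/20$ indices. This follows from Proposition~\ref{prop:list} in Appendix~\ref{ap:list} with $\gamma=R/2$: if $y_j=w_jf(\alpha_j)$, let $B$ be the annihilator polynomial of the exceptional points, and put $A=Bf$.

\smallskip
Entropy $H$ and mutual information $\MI$ are taken with natural logarithms. We quote three results about abelian groups.

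\smallskip
(A1) \emph{Pl\"unnecke's inequality} \cite[Ch.~6]{TaoVu}. If $|G+G|\le L|G|$, then the $t$-fold sumset satisfies $|tG|\le L^t|G|$.

(A2) \emph{Balog--Szemer\'edi--Gowers theorem} \cite[Ch.~2]{TaoVu}. If $L\ge2$, $|G|\le p$, and the equation $a+b=a'+b'$ has at least $p^3/L$ solutions in $G$, then some $G'\subseteq G$ satisfies $|G'|\ge L^{-O(1)}p$ and $|G'+G'|\le L^{O(1)}p$.

(A3) \emph{Very small entropic distance} \cite[Thm.~1.3]{GMT}. For independent $X,Y$, let $\mathrm d(X,Y)=H(X-Y)-\frac12H(X)-\frac12H(Y)$. There is an absolute constant $\epsilon_0>0$ such that if $\mathrm d(X,Y)\le\epsilon_0$, then $\mathrm d(X,U)\le12\,\mathrm d(X,Y)$ for some $U$ uniformly distributed on a finite subgroup.

\subsection{The linearity theorem}

\begin{theorem}\label{thm:lin}
Let $I\subseteq[n]$ with $|I|\ge(1-R/60)n$. For $j\in I$, let $G_j\subseteq F^2$ be the graph of a partial function $\phi_j$ from $F$ to $F$, with $|G_j+G_j|\le Kp$. Suppose that for at least $K^{-n}p^k$ words $x\in\cC$ there is $y\in\cC^\perp$ such that $(x_j,y_j)\in G_j$ for all $j\in I$. Then for all but $\delta n$ indices $j\in I$, the function $\phi_j$ agrees with an affine function at $K^{-O(1)}p$ or more points.
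\end{theorem}

\begin{IEEEproof}
By (F2), after deleting at most $\min(\delta/2,R/60)n$ indices from $I$ we may assume that $|G_j|\ge K^{-O(1)}p$. Now $|I|\ge(1-R/30)n$ and $|G_j+G_j|\le K^{O(1)}|G_j|$. Let
$$
\Gamma=\{(x,y)\in\cC\times\cC^\perp:(x_j,y_j)\in G_j\text{ for all }j\in I\}.
$$
Since $|I|\ge n-k$, the word $x$ determines $y$ on $\Gamma$. We proceed in three steps.
\begin{enumerate}
\item[$(i)$] Choose a random walk with steps in $\Gamma$ such that the growth of its entropy bounds the total growth of the entropies of its coordinates.
\item[$(ii)$] Use list recovery to bound the former growth as long as the latter is moderate. The two bounds sustain each other for $n$ steps.
\item[$(iii)$] Deduce that in most coordinates the walk stays close to a coset of a line.
\end{enumerate}

For a random element $X$ of $\Gamma$, let $S^t$ be the sum of $t$ independent copies of $X$. Denote the $j$th coordinate pairs by $X_j,S^t_j\in F^2$, and put
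$$
\sigma=k\ln p-H(X),\qquad \sigma_j=\ln p-H(X_j),\qquad
\cE(t)=\sum_{j\in I}\big(H(S^t_j)-H(X_j)\big).
$$
The numbers $\sigma,\sigma_j$ and the summands of $\cE(t)$ are nonnegative. Steps $(i)$ and $(ii)$ are carried out in two lemmas.

\begin{lemma}\label{lem:choice}
One can choose $X$ so that $\sigma\le2n\ln K$, $\sum_{j\in I}\sigma_j\le(2/R)n\ln K$, and
\begin{equation}\label{eq:spread}
\frac R2\sum_{j\in I}\MI(S^t_j;W)\le \MI(S^t;W)
\end{equation}
for every $t\ge1$ and every finitely valued $W$ jointly distributed with $S^t$.
\end{lemma}

\begin{lemma}\label{lem:boot}
Let $X$ be as in Lemma~\ref{lem:choice}, and let $\ell=n^{R/400}$. If $t\le n$ and $\cE(t)\le(R/120)n\ln\ell$, then $\cE(t)\le(6/R)n\ln K$.
\end{lemma}

Assume these lemmas. The difference $H(S_j^{t+1})-H(S_j^t)$ is the mutual information between $S^{t+1}_j$ and its last summand. By data processing it is at most
$$
H(S^2_j)-H(X_j)\le\ln K+\sigma_j.
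$$
Hence $\cE(t+1)\le\cE(t)+(3/R)n\ln K$. We have $\cE(1)=0$, and $(9/R)\ln K\le(R/120)\ln\ell$ when $c$ is small. Induction and Lemma~\ref{lem:boot} give $\cE(n)\le(6/R)n\ln K$. By Markov's inequality, all but $\delta n/2$ indices $j\in I$ satisfy
\begin{equation}\label{eq:narrow}
\ln p-O(\ln K)\le H(X_j)\le H(S_j^n)\le\ln p+O(\ln K).
\end{equation}

Fix such a $j$. For some power of two $t\le n/2$,
$$
\mathrm d(S_j^t,-S_j^t)=H(S_j^{2t})-H(S_j^t)=O(\ln K/\ln n),
$$
where the distance is taken between independent copies. For small $c$, (A3) gives a subgroup $V\le F^2$ whose uniform distribution $U$ satisfies $\mathrm d(S^t_j,U)\le1/2$. Note that $H(S_j^t-U)=H(S_j^t\bmod V)+\ln|V|$, and that this quantity is at least $\max(H(S^t_j),\ln|V|)$. Therefore
$$
\big|H(S_j^t)-\ln|V|\big|\le1,\qquad H(X_j\bmod V)\le H(S_j^t\bmod V)\le1.
$$
By \eqref{eq:narrow}, $|V|=p$, so $V$ is a line, and $H(X_j\mid X_j\bmod V)\ge\ln p-O(\ln K)$. Some coset of $V$ thus contains $K^{-O(1)}p$ points of $G_j$. This coset is not vertical because $G_j$ is a graph.
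\end{IEEEproof}

\vspace*{.1in}{\em Proof of Lemma~\ref{lem:choice}:}
Among all distributions on $\Gamma$, choose one that minimizes
$$
\Phi(X)=\sigma-\frac R2\sum_{j\in I}\sigma_j.
$$
The uniform distribution shows that $\Phi(X)\le n\ln K$. Write $X=(x,y)$. Then $H(X)=H(x)$, and $H(X_j)=H(x_j)$ for $j\in I$. Any $k$ coordinates determine $x$, so averaging over $k$-subsets gives $H(x)\le\frac kn\sum_{j=1}^nH(x_j)$. Hence $\sum_{j\in I}\sigma_j\le\sigma/R$ and $\Phi(X)\ge\sigma/2$. This proves the first two assertions.

Every conditional distribution of $X$ is supported on $\Gamma$. Thus $\Phi(X\mid W=w)\ge\Phi(X)$, and averaging over $w$ gives \eqref{eq:spread} for $t=1$. For general $t$, write $S^t=X^1+\dots+X^t$. We may assume that $W$ is conditionally independent of the summands given $S^t$. By the chain rule and the independence of the summands,
\begin{align*}
\MI(S^t;W)&=\sum_{i=1}^t\MI(X^i;W,X^{<i})
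\ge\frac R2\sum_{j\in I}\sum_{i=1}^t\MI(X^i_j;W,X_j^{<i})\\
&=\frac R2\sum_{j\in I}\MI(X^1_j,\dots,X^t_j;W)
\ge\frac R2\sum_{j\in I}\MI(S_j^t;W).
\end{align*}
This proves the lemma. \hfill$\blacksquare$

\vspace*{.1in}{\em Proof of Lemma~\ref{lem:boot}:}
Now write $S^t=(x,y)$. Since $H(x_j)\ge H(X_j)$, we have $\sum_{j\in I}H(y_j\mid x_j)\le\cE(t)$. Define lists of size at most $\ell$ by
$$
\Gamma_j(a)=\{b:\Pr(y_j=b\mid x_j=a)\ge1/\ell\},
$$
and call $j\in I$ a miss if $y_j\notin\Gamma_j(x_j)$. By Markov's inequality, the probability $q_j$ of a miss at $j$ is at most $H(y_j\mid x_j)/\ln\ell$. So $\sum_jq_j\le Rn/120$.

Let $W$ be the indicator of the event that there are more than $Rn/60$ misses, and let $\pi=\Pr(W=1)$. If $\pi>0$, let $q_j'$ be the probability of a miss at $j$ given $W=1$. Then $\sum_j(q_j'-q_j)\ge Rn/120$. From \eqref{eq:spread} and Pinsker's inequality,
$$
\pi\ln(e/\pi)\ge H(W)\ge\frac R2\sum_{j\in I}2\pi(q_j'-q_j)^2\ge\pi R(R/120)^2n.
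$$
Thus $\pi\le e^{-\Omega(n)}$.

Given $x$ and $W=0$, there are at most $e^{\sqrt n}$ possibilities for $y$, by (F3). To handle $W=1$, let $T$ be the intersection of $tG_j$ with a vertical line. Since $G_j$ is a graph, $|T||G_j|=|T+G_j|\le|(t+1)G_j|$, and (A1) gives $|T|\le K^{O(t)}$. So, given $x$, there are always at most $K^{O(tn)}$ possibilities for $y$. It follows that
$$
H(S^t)\le k\ln p+\ln2+\sqrt n+\pi\cdot O(n^2\ln K)\le H(X)+3n\ln K.
$$
Finally, apply \eqref{eq:spread} with $S^t-X^1$ in the role of $W$. It becomes $\frac R2\cE(t)\le H(S^t)-H(X)$, and the lemma follows. \hfill$\blacksquare$

\begin{remark}{\rm
Small doubling alone does not force linearity in $\ff_p$, as functions such as $x\mapsto\lfloor\theta x\rfloor$ on $\{0,\dots,p-1\}$ show. Functions of this kind are the reason that nilsequences appear in the general inverse theory of uniformity norms. Theorem~\ref{thm:lin} excludes them, and so we will not need that theory. Passing to a minimizer is an idea of Petridis \cite{Petridis}, used with entropy in \cite{GGMT}.}
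\end{remark}

\section{Counting codewords in products of sets at any rate}\label{sect:count}

\begin{theorem}\label{thm:count}
For every $R>0$ there is $c>0$ such that the following holds for all sufficiently large $n$. Let $\cC$ be an $(n,k)$ RS code over a prime field $\ff_p$ with $k\ge Rn$, and let $2\le K\le n^c$. Let $A_1,\dots,A_n\subseteq\ff_p$ be nonempty sets, at most $k/2$ of which have fewer than $p/K$ elements. Then
\begin{equation}\label{eq:count}
|\cC\cap(A_1\times\dots\times A_n)|=(1+\theta)\,p^{k-n}\prod_{j=1}^n|A_j|,\qquad|\theta|\le e^{-cn/K^2}.
\end{equation}
\end{theorem}

We begin with the notation for the proof. For $g=(g_1,\dots,g_n)$, where $g_j:F\to\mathbb C$, put
$$
\Lambda(g)=\E_{x\in\cC}\prod_{j=1}^ng_j(x_j).
$$
A function is \emph{bounded} if its modulus is at most $1$. Norms and inner products are taken with respect to the uniform probability measure. Let
$$
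\chi(x)=e^{2\pi ix/p},\qquad \hat u(v)=\E_xu(x)\chi(-vx),\qquad \Delta_tu(x)=u(x+t)\overline{u(x)},
$$
and write $\Delta_y=\Delta_{y_1}\cdots\Delta_{y_r}$ for $y=(y_1,\dots,y_r)$. The Gowers seminorms are defined by $\|u\|_{U^r}^{2^r}=\E_{x,y}\Delta_yu(x)$. We use the standard iterated Cauchy--Schwarz inequality: if $V_1,\dots,V_r$ are subgroups of a finite abelian group $V$, and each $b_i$ is bounded and does not depend on $x_i$, then
\begin{equation}\label{eq:CS}
\Big|\E_{f\in V,\,x_i\in V_i}\,\Phi(f+x_1+\dots+x_r)\prod_{i=1}^rb_i(f,x_1,\dots,x_r)\Big|^{2^r}
\le\E_{f\in V,\,z_i\in V_i}\,\Delta_{z_1}\cdots\Delta_{z_r}\Phi(f).
\end{equation}

The \emph{dual function of order $s$} of a bounded function $u$ is
$$
\cD_su(x)=\E_{t\in F^{s+1}}\prod_{\omega\in\{0,1\}^{s+1}\setminus\{0\}}u_\omega(x+\omega\cdot t),
$$
where $u_\omega=u$ if $\omega$ has odd weight and $u_\omega=\bar u$ otherwise. It is bounded and satisfies $\langle u,\cD_su\rangle=\|u\|_{U^{s+1}}^{2^{s+1}}$. The map $\cD_s$ commutes with invertible affine substitutions and with multiplication by $\chi(P)$ when $\deg P\le s$. The substitution $t_i\mapsto t_i-x_i$ shows that $\cD_su(f+x_1+\dots+x_{s+1})$ is an average of products of bounded functions, each independent of some $x_i$.

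Fix a degree bound $\nu$. An \emph{$s$-atom} is a function $\chi(P)\cD_su$ with $\deg P\le\nu$ and $u$ bounded. In particular, a $0$-atom is a scalar multiple of $\chi(P)$. Define the seminorm
$$
\|u\|_{(s)}=\max_{\deg P\le\nu}\|u\,\chi(-P)\|_{U^{s+1}}.
$$
It is unchanged by invertible affine substitutions and by multiplication by $\chi(P)$, $\deg P\le\nu$. A bounded function $u$ has inner product $\|u\|_{(s)}^{2^{s+1}}$ with some $s$-atom.

\begin{definition}\label{def:ann}
Let $\bP=(P_1,\dots,P_n)$, where $P_j=\sum_{i\le\nu}\lambda_{j,i}x^i$, and put $L_i(G)=\sum_j\lambda_{j,i}G(\alpha_j)$ for $G\in F[X]$. Let $B\ne0$ be a polynomial of degree at most $m$. We say that $(B,m)$ \emph{annihilates $\bP$ above degree $s$} if
$$
L_i(G)=0\quad\text{whenever }s<i\le\nu,\quad B\mid G,\quad\deg G\le i(k-1)-m.
$$
\end{definition}

In this case the function $f\mapsto\sum_{i>s}L_i(f^i)$ on $\cP_k$ is constant on each coset of
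$$
V(B,m)=\{f\in\cP_{k-m}:B\mid f\}.
$$
Indeed, for $f_1\in V(B,m)$ the difference $(f+f_1)^i-f^i$ is a multiple of $B$ of degree at most $i(k-1)-m$. Note that $\dim V(B,m)\ge k-2m$.

\begin{definition}\label{def:ctl}
Let $b=\lceil\delta n\rceil$. A multilinear form $\Lambda'$ is \emph{$(s,\delta)$-controlled}, with constants $C_0,c_0>0$, if the following holds whenever $J\subseteq[n]$ has size $b$, $\|g_j\|_1\le1$ for $j\in J$, and $g_j$ is bounded for $j\notin J$.
\begin{enumerate}
\item[$(a)$] $|\Lambda'(g)|\le1$.
\item[$(b)$] If $2\le L\le n^{c_0}$, and for at least $b/4$ indices $j\in J$ the function $g_j$ is bounded with $\|g_j\|_{(s)}\le L^{-C_0}$, then $|\Lambda'(g)|\le L^{-n}$.
\end{enumerate}
\end{definition}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:count}]
The plan has three parts.
\begin{enumerate}
\item[$(i)$] Show that $\Lambda(g)$ is negligible unless almost all the $g_j$ correlate with polynomial phases.
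\item[$(ii)$] Show by list recovery that, up to changes in a small number of coordinates, only $e^{O(\sqrt n)}$ tuples of phases contribute to a given $\Lambda(g)$.
\item[$(iii)$] Show that the zero tuple gives the main term and that each of the others contributes at most $e^{-\Omega(n/K^2)}$.
\end{enumerate}
Part $(i)$ rests on two lemmas, whose proofs are postponed.

\begin{lemma}\label{lem:inv}
Let $R>1/\nu$ and $0\le s\le\nu$. If the $g_j$ are bounded and $|\Lambda(g)|\ge K^{-n}$, then $\|g_j\|_{(s)}\ge K^{-O(1)}$ for all but $\delta n$ indices $j$. Moreover, if $R-2\delta>1/\nu$, then $\Lambda$ is $(s,\delta)$-controlled with constants depending only on the fixed parameters.
\end{lemma}

\begin{lemma}\label{lem:rep}
Fix $s,\delta,C_0,c_0$. Given $K$ and bounded functions $g_1,\dots,g_n$, there are sets $\cL_1,\dots,\cL_n$, each consisting of $K^{O(1)}$ $s$-atoms, with the following property. Let $I\subseteq[n]$, and let $\Lambda'$ be any $(s,\delta)$-controlled form with these constants such that $|\Lambda'(g)|\ge K^{-n}$. Then there is a tuple $g'$ of bounded functions such that $g'_j=g_j$ for $j\notin I$, $g_j'\in\cL_j$ for all but $\delta n$ indices $j\in I$, and $|\Lambda'(g')|\ge K^{-O(n)}$.
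\end{lemma}

Condition on the coordinates with $|A_j|<p/K$. By (F1), after halving $R$ we may assume that all the sets have size at least $p/K$. Put
$$
a_j=\frac p{|A_j|}1_{A_j},\qquad g_j=a_j/K.
$$
The $g_j$ are bounded, and we have to estimate $\Lambda(a)-1$. Fix $\nu>1/R$, and let $m=\lfloor Rn/20\rfloor$. Choose $\delta\le R/10$ so small that $R-2\delta>1/\nu$ and $C_\nu\lceil\delta n\rceil\le m$, where $C_\nu$ is the constant of Proposition~\ref{prop:weyl} in Appendix~\ref{ap:weyl}. By Lemma~\ref{lem:inv}, $\Lambda$ is $(0,\delta)$-controlled. Apply Lemma~\ref{lem:rep} with $s=0$, with the corresponding constants, and with $K^2$ in place of $K$. Let $\cL_j'$ consist of $0$ and the polynomials that occur in the atoms of $\cL_j$, with their constant terms removed.

Call $\bP\in\prod_j\cL'_j$ a \emph{relation} if some $(B,m)$ annihilates it above degree $0$. Fix one such $B$ for each relation, taking $B=1$ for $\bP=0$. Let $\cM$ be a maximal family of relations that contains $0$ and in which any two members differ in more than $k/2$ coordinates.

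For a relation and $1\le i\le\nu$, the vector $(\lambda_{j,i}B(\alpha_j))_j$ is orthogonal to the RS code of dimension $k-2m$. Hence $\lambda_{j,i}B(\alpha_j)=w_jQ_i(\alpha_j)$ for a polynomial $Q_i$ of degree less than $n-k+2m\le(1-R/2)n$. By Proposition~\ref{prop:list}, there are at most $e^{\sqrt n}$ possibilities for each fraction $Q_i/B$. Two relations with the same $\nu$ fractions differ in at most $2m$ coordinates. Therefore
\begin{equation}\label{eq:few}
|\cM|\le e^{\nu\sqrt n}.
\end{equation}

For $\bP\in\cM$, let $Z=\{j:B(\alpha_j)=0\}$. For any tuple $u$ of functions define $\Lambda_\bP(u)=\Lambda(\Pi_1u_1,\dots,\Pi_nu_n)$, where
$$
\Pi_ju_j=u_j\quad(j\in Z),\qquad
\Pi_ju_j=\langle u_j,\chi(P_j)\rangle\chi(P_j)\quad(j\notin Z).
$$
None of $\|\cdot\|_1$, $\|\cdot\|_\infty$, $\|\cdot\|_{(0)}$ is increased by $\Pi_j$. So $\Lambda_\bP$ is controlled with the same constants as $\Lambda$, and so is
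$$
\Lambda'=\frac1{|\cM|+1}\Big(\Lambda-\sum_{\bP\in\cM}\Lambda_\bP\Big).
$$
Since $|Z|\le m\le k$,
\begin{equation}\label{eq:prod}
|\Lambda_\bP(u)|\le\prod_{j\notin Z}|\langle u_j,\chi(P_j)\rangle|\prod_{j\in Z}\|u_j\|_1.
\end{equation}
We also have
\begin{equation}\label{eq:exact}
\Lambda_\bP(u)=\Lambda(u)\quad\text{if }u_j\chi(-P_j)\text{ is constant for all but }k-2m\text{ indices }j.
\end{equation}
To see this, restrict to a coset of $V(B,m)$. There the product $\prod_j\chi(P_j(x_j))$ and the coordinates in $Z$ are constant, while any $k-2m$ coordinates outside $Z$ are independent and uniform. Thus each factor $u_j\chi(-P_j)$ with $j\notin Z$ can be replaced by its mean.

We claim that $|\Lambda'(g)|<K^{-2n}$. Otherwise Lemma~\ref{lem:rep} gives a bounded tuple $g'$ with $|\Lambda'(g')|\ge K^{-O(n)}$, such that outside a set of at most $\delta n$ indices $g_j'$ is a multiple of $\chi(P_j')$ with $P'_j\in\cL_j'$. Put $P_j'=0$ on that set. By Weil's bound \cite[Thm.~5.38]{LN}, $|\E\chi(P)|\le\nu/\sqrt p$ when $1\le\deg P\le\nu$. So if $\bP\in\cM$ is at Hamming distance more than $k/4$ from $\bP'$, then \eqref{eq:prod} gives
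\begin{equation}\label{eq:far}
|\Lambda_\bP(g')|\le(\nu/\sqrt p)^{k/4-m-\delta n}\le n^{-\Omega(n)}.
\end{equation}

There are two cases. If some member of $\cM$ is within distance $k/2$ of $\bP'$, take a nearest one. Its term in $\Lambda'(g')$ cancels $\Lambda(g')$ by \eqref{eq:exact}, and all the other members are at distance more than $k/4$ from $\bP'$. If there is no such member, then $\bP'$ is not a relation, by the maximality of $\cM$. Proposition~\ref{prop:weyl} with $s=0$ then gives $|\Lambda(g')|<p^{-\delta n}$. In both cases \eqref{eq:far} implies $|\Lambda'(g')|\le n^{-\Omega(n)}$. This is a contradiction when $c$ is small, and the claim follows.

Since $a_j=Kg_j$, the claim says that
$$
\Big|\Lambda(a)-\sum_{\bP\in\cM}\Lambda_\bP(a)\Big|\le(|\cM|+1)K^{-n}.
$$
The zero relation contributes exactly $1$. A nonconstant $P$ of degree at most $\nu$ takes each value at most $\nu$ times. Hence, for any arc of the unit circle of length $\pi/(2\nu K)$, at least half of the elements $x\in A_j$ have $\chi(P(x))$ outside this arc. It follows that $|\langle a_j,\chi(P)\rangle|\le1-\Omega(K^{-2})$. Each nonzero $\bP\in\cM$ has at least $k/4$ nonconstant coordinates outside $Z$, so \eqref{eq:prod} gives $|\Lambda_\bP(a)|\le e^{-\Omega(n/K^2)}$. Together with \eqref{eq:few}, this proves \eqref{eq:count}.
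\end{IEEEproof}

\vspace*{.1in}
We prove Lemma~\ref{lem:rep} first, because it is used in the proof of Lemma~\ref{lem:inv}.

\vspace*{.1in}{\em Proof of Lemma~\ref{lem:rep}:}
We may assume $\delta<1$. Put
$$
L=K^{18/\delta},\qquad\kappa=L^{-2C_0},\qquad M=\kappa^{-2^{s+1}}.
$$
We first show, following \cite{GowersWolf}, that every bounded function $f$ can be written as
\begin{equation}\label{eq:dec}
f=a+Lu+v,\qquad\|u\|_\infty\le1,\quad\|u\|_{(s)}\le\kappa,\quad\|v\|_1\le2/L,
\end{equation}
where $a$ is a linear combination of at most $\lceil M^2L^2\rceil$ $s$-atoms whose coefficients have absolute sum at most $M$.

Drop the restriction on the number of atoms, and require $\|v\|_1\le1/L$. The functions that have such a representation form a compact, convex, balanced set. If $f$ lies outside it, there is $\psi$ such that $|\langle f,\psi\rangle|>1$ and $|\langle\cdot,\psi\rangle|\le1$ on the set. Testing on the functions $v$ gives $\|\psi\|_\infty\le L$. Testing on the atoms then gives $\|\psi/L\|_{(s)}^{2^{s+1}}\le1/M$. So we may test on $Lu$ with $u=\psi/L$, which gives $\|\psi\|_2\le1$. This contradicts $|\langle f,\psi\rangle|>1$. Finally, sample $\lceil M^2L^2\rceil$ atoms independently, with probabilities proportional to the moduli of their coefficients. This approximates $a$ with expected squared $L^2$ error at most $L^{-2}$, and we add the error to $v$.

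Fix a constant $\eta>0$ with $\eta\le\delta/12$ and $M^\eta\le K$; it can be chosen independently of $K$. We now describe one round of replacement. Take $J\subseteq I$ of size $b=\lceil\delta n\rceil$, decompose each $g_j$, $j\in J$, as in \eqref{eq:dec}, and expand $\Lambda'(g)$ into $3^b$ terms.

Consider a term with at most $\eta n$ factors $a_j$. If it has at least $b/4$ factors $Lu_j$, then Definition~\ref{def:ctl}$(b)$, applied with $L^2$, bounds it by $K^nL^bL^{-2n}$. Otherwise it has at least $2b/3$ factors $v_j$, and Definition~\ref{def:ctl}$(a)$ bounds it by $(2K)^nL^{b/4-2b/3}$. The sum of all these terms has modulus at most
$$
(6K)^nL^{-b/3}\le K^{-n}/2.
$$

Hence, in the expansion based on $g_j=a_j+(g_j-a_j)$, some term with more than $\eta n$ factors $a_j$ has modulus at least $K^{-n}2^{-n-1}$. In this term, replace each $a_j$ by a suitable one of its atoms, and divide each $g_j-a_j$ by $2M$. We obtain a bounded tuple on which $|\Lambda'|\ge(8KM)^{-n}$. Declare the coordinates that now carry these atoms finished.

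Repeat the round with $8KM$ in place of $K$, always choosing $J$ among the unfinished coordinates of $I$, until fewer than $b$ of them remain. This takes at most $1/\eta$ rounds, so the final value is at least $K^{-O(n)}$. Fix the decomposition \eqref{eq:dec} in advance for each function and each round. Then the function at an unfinished coordinate $j$ depends only on $g_j$ and on the set of earlier rounds in which $j$ was chosen. There are $O(1)$ such sets. We let $\cL_j$ consist of all the atoms that can arise at $j$. \hfill$\blacksquare$

\vspace*{.1in}{\em Proof of Lemma~\ref{lem:inv}:}
For each $s$, the second assertion follows from the first. Indeed, Definition~\ref{def:ctl}$(a)$ holds because the coordinates in $J$ are independent. For $(b)$, condition on the coordinates of $J$ other than the given $b/4$ or more. By (F1) we obtain a code of length at least $n/2$ and rate at least $R-2\delta>1/\nu$. Apply the first assertion to it, with $\delta/5$ and $L^2$ in place of $\delta$ and $K$.

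We prove the first assertion by downward induction on $s$, for all $R>1/\nu$ and all $\delta$ together. We may assume that $\delta$ is small. It suffices to show that every set $J$ of size $\lceil\delta n\rceil$ contains an index with $\|g_j\|_{(s)}\ge K^{-O(1)}$.

For $s=\nu$, split $[n]\setminus J$ into $\nu+1$ sets of size at most $k-|J|$. Let $V_i$ consist of the codewords that vanish on the $i$th set. Each $V_i$ projects onto $F^J$, so \eqref{eq:CS} gives $|\Lambda(g)|\le\prod_{j\in J}\|g_j\|_{U^{\nu+1}}$. This proves the induction base.

The step from $s=1$ to $s=0$ follows from $\|u\|_{U^2}^2\le\max_v|\hat u(v)|$, valid for bounded $u$. The other steps use the following extension of Theorem~\ref{thm:lin}.

\begin{claim}\label{claim:multi}
Let $r\ge1$ and $R>0$. Suppose that $u_1,\dots,u_n$ are bounded and
\begin{equation}\label{eq:spec}
\E_{z\in\cC^r}\max_{v\in\cC^\perp}\prod_{j=1}^n\big|\widehat{\Delta_{z_j}u_j}(v_j)\big|\ge K^{-n}.
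\end{equation}
Then for all but $\delta n$ indices $j$ there is $\lambda\in F$ such that $\|u_j\,\chi(-\lambda x^{r+1})\|_{U^{r+1}}\ge K^{-O(1)}$.
\end{claim}

Suppose that the lemma holds for some $s\ge2$, and let us prove it for $s-1$. Choose $\delta'$ much smaller than $\delta/C_\nu$. By the induction hypothesis, $\Lambda$ is $(s,\delta')$-controlled. Apply Lemma~\ref{lem:rep} to $g$ with $I=[n]\setminus J$ to obtain $g'$, and then to $g'$ with $I=J$ to obtain $g''$. Both $|\Lambda(g')|$ and $|\Lambda(g'')|$ are at least $K^{-O(n)}\ge p^{-\delta'n}$. Outside a set $E$ of size at most $2\delta'n$, the function $g''_j$ is $\chi(P_j)$ times a dual function of order $s$. Put $P_j=0$ for $j\in E$.

By Proposition~\ref{prop:weyl}, some $(B,m)$ with $m\le\delta n/4$ annihilates $\bP$ above degree $s$, and $B(\alpha_j)=0$ for $j\in E$. Let $P_j^+$ be the sum of the terms of $P_j$ of degree greater than $s$. Then $\prod_j\chi(P_j^+(x_j))$ is constant on the cosets of $V(B,m)$.

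Now return to $g'$. Choose a coset on which the average of $\prod_jg_j'$ has modulus at least $K^{-O(n)}$. Multiply every $g_j'$ by $\chi(-P_j^+)$, discard the constant coordinates, and apply (F1). We arrive at an RS code of length at least $n-m$ and dimension at least $k-2m\ge\max(|J|,k/2)$, which we again call $\cC$, and at bounded functions $u_j$ such that
\begin{equation}\label{eq:reduced}
\Big|\E_{x\in\cC}\prod_{j\in J'}u_j(x_j)\prod_{j\notin J'}\cD_su_j(x_j)\Big|\ge K^{-O(n)}.
\end{equation}
Here $J'\subseteq J$, $|J'|\ge3\delta n/4$, and $\|u_j\|_{(s-1)}=\|g_j\|_{(s-1)}$ for $j\in J'$.

Expand each dual function, and fix its last two variables $t_s,t_{s+1}$. Write $x=f+x^1+\dots+x^{s-1}$ with independent uniform codewords, and substitute $t_i\mapsto t_i-x^i_j$ for $i<s$ in the $j$th dual function. Every factor with $(\omega_1,\dots,\omega_{s-1})\ne0$ is now independent of some $x^i$. Remove these factors by \eqref{eq:CS}, and then average over the fixed variables using Jensen's inequality. The three remaining factors of each dual function form a dual function of order $1$, so \eqref{eq:reduced} gives
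$$
K^{-O(n)}\le\E_{z\in\cC^{s-1}}\E_{x\in\cC}\prod_{j\in J'}\Delta_{z_j}u_j(x_j)\prod_{j\notin J'}\cD_1(\Delta_{z_j}u_j)(x_j).
$$
The Fourier coefficients of $\cD_1w$ are $|\hat w|^2\hat w$. Hence the right-hand side is at most
$$
\E_z\sum_{v\in\cC^\perp}\prod_j\big|\widehat{\Delta_{z_j}u_j}(v_j)\big|\prod_{j\notin J'}\big|\widehat{\Delta_{z_j}u_j}(v_j)\big|^2.
$$
A dual codeword is determined by its coordinates outside $J'$. So by Parseval's identity the second products sum to at most $1$, and we obtain \eqref{eq:spec} with $r=s-1$ and $K^{O(1)}$ in place of $K$. Claim~\ref{claim:multi}, applied with $\delta/2$, gives $j\in J'$ with $\|u_j\|_{(s-1)}\ge K^{-O(1)}$. This completes the induction step.

\vspace*{.1in}{\em Proof of Claim~\ref{claim:multi}:}
Fix $\epsilon>0$ with $(4r+3)\epsilon\le\min(\delta,R/60)$, and let $\tau=K^{-2/\epsilon}$. A \emph{system} is a set $I\subseteq[n]$ together with functions $\phi_j:Y_j\to F$, $j\in I$, where $Y_j\subseteq F^r$, such that
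$$
\big|\widehat{\Delta_yu_j}(\phi_j(y))\big|\ge\tau\quad\text{for all }y\in Y_j.
$$
Its \emph{weight} is the probability over $z\in\cC^r$ that $z_j\in Y_j$ for all $j\in I$ and $(\phi_j(z_j))_{j\in I}$ is the restriction of a dual codeword. A \emph{subsystem} is obtained by shrinking the sets $Y_j$. Deleting indices from $I$ does not decrease the weight.

With probability at least $K^{-n}/2$, the maximum in \eqref{eq:spec} is at least $K^{-n}/2$, and then all but $\epsilon n$ of its factors are at least $\tau$. A bounded function has at most $\tau^{-2}$ Fourier coefficients of modulus at least $\tau$; number them in some order. Applying the pigeonhole principle to the set of exceptional indices and to these numbers, we obtain a system with $|I|\ge(1-\epsilon)n$ and weight at least $K^{-O(n)}$.

We refine this system by the following procedure. Suppose that its weight is at least $K_1^{-n}$, and that a property of partial functions satisfies this condition:
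\begin{quote}
$(*)$ In every subsystem of weight at least $(2K_1)^{-n}$, all but $2\epsilon n$ of the functions have a restriction with the property to a set of density at least $\kappa$.
\end{quote}
From each $Y_j$, remove such sets one at a time for as long as possible. This divides $Y_j$ into at most $1/\kappa$ pieces and a remainder. For each $j$, choose either the remainder or the union of the pieces, so that the weight is at least $(2K_1)^{-n}$. By $(*)$, the remainder is chosen for at most $2\epsilon n$ indices. Delete them, and choose one piece for each of the other indices. We can do this so that the weight is at least $(\kappa/2K_1)^n$, and now all the functions have the property.

For $i=1,\dots,r$ in turn, we apply this procedure to the following two properties. Both are preserved by restriction, and we will always have $K_1,1/\kappa\le K^{O(1)}$.
\begin{enumerate}
\item[$(a_i)$] On each line in the $i$th coordinate direction, the graph $G$ of the function satisfies $|G+G|\le K^{O(1)}p$.
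\item[$(b_i)$] For each value of $(y_{i+1},\dots,y_r)$, the function agrees on its domain with a multi-affine polynomial in $y_1,\dots,y_i$.
\end{enumerate}

Let us verify $(*)$ for $(a_i)$. By (F2), all but $2\epsilon n$ of the domains have density at least $K^{-O(1)}$. Such a domain has density at least $K^{-O(1)}$ on at least a $K^{-O(1)}$ fraction of the lines. We use the following result of Gowers \cite[Prop.~6.1]{Gowers}: if $w$ is bounded and $\sum_{t\in Y}|\widehat{\Delta_tw}(\phi(t))|^2\ge\rho p$, then $a+b=a'+b'$ has at least $\rho^4p^3$ solutions in the graph of $\phi:Y\to F$. Apply this result and (A2) on each of these lines, and take the union of the resulting sets.

Next we verify $(*)$ for $(b_i)$, given $(a_i)$ and $(b_{i-1})$; the property $(b_0)$ is vacuous. With probability at least $K^{-O(n)}$ over the codewords $z^{i'}$, $i'\ne i$, the conditional weight of the subsystem is at least $K^{-O(n)}$. For each such choice, Theorem~\ref{thm:lin} shows that all but $\epsilon n$ of the $\phi_j$ agree with an affine function at $K^{-O(1)}p$ points of the corresponding line. By (F2), for all but $2\epsilon n$ indices $j$ this happens on at least a $K^{-O(1)}$ fraction of the lines in direction $i$.

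Fix such a $j$, and write $y=(y',t,y'')$ with $t=y_i$. On a set $Y$ of density $\rho\ge K^{-O(1)}$ we have
$$
\phi_j(y)=Q_{t,y''}(y')=\ell_{y',y''}(t),
$$
where each $Q_{t,y''}$ is multi-affine and each $\ell_{y',y''}$ is affine. By convexity, three independent random points of a random line all lie in $Y$ with probability at least $\rho^3$. So there are $t_1\ne t_2$ such that at least a $\rho^3-1/p$ fraction of all points $(y',t,y'')$ lie in $Y$ together with $(y',t_1,y'')$ and $(y',t_2,y'')$. At these points
$$
\phi_j(y)=\frac{t-t_2}{t_1-t_2}\,Q_{t_1,y''}(y')+\frac{t-t_1}{t_2-t_1}\,Q_{t_2,y''}(y'),
$$
which gives $(b_i)$.

After these $2r$ refinements and one more use of (F2), for all but $(4r+3)\epsilon n$ indices $j$ there is a multi-affine polynomial $\phi$ such that
$$
\E_y\big|\widehat{\Delta_yu_j}(\phi(y))\big|^2\ge K^{-O(1)}.
$$
Write $\phi=\lambda y_1\cdots y_r+\phi'$, where every monomial of $\phi'$ omits a variable, and let $u=u_j\,\chi(-\lambda x^{r+1}/(r+1)!)$. The last average equals
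$$
\E_y\big|\widehat{\Delta_yu}(\phi'(y))\big|^2=\E_{x,y,t}\,\Delta_t\Delta_yu(x)\,\chi(-t\phi'(y)).
$$
Here $u(x+y_1+\dots+y_r+t)$ is multiplied by bounded factors, each independent of one of $y_1,\dots,y_r,t$. By \eqref{eq:CS}, the average is at most $\|u\|_{U^{r+1}}$. This proves the claim, and with it Lemma~\ref{lem:inv}. \hfill$\blacksquare$

\section{Repair bandwidth for any number of erasures}\label{sect:repair}

\begin{theorem}\label{thm:repair}
For every $R>0$ there is $c'>0$ such that, for all sufficiently large $n$, every $(n,k)$ RS code $\cC$ over a prime field $\ff_p$ with $k\ge Rn$ satisfies
$$
c'n\log_2n\le N(\cC,\cF,\cR)\le k\lceil\log_2p\rceil
$$
for all disjoint $\cF,\cR$ with $\cF\ne\emptyset$ and $|\cR|\ge k$. In particular, $N(\cC,\cF,\cR)=\Theta(k\log p)$ if $p\le n^{O(1)}$.
\end{theorem}

\begin{IEEEproof}
The upper bound is the trivial scheme. Let $c$ be the constant of Theorem~\ref{thm:count}, and suppose that a repair scheme has $\sum_jb_j\le(ck/3)\log_2n$. For $j\in\cR$, let $A_j$ be a largest fiber of $\mu_j$, so that $|A_j|\ge2^{-b_j}p$. At most $k/3$ of these sets have size less than $p/n^c$. Fix $i\in\cF$ and $a\in F$. Put $A_i=\{a\}$, and put $A_j=F$ for the remaining indices. By Theorem~\ref{thm:count}, the product of these sets contains a codeword. Thus the same messages are consistent with every value of the $i$th node, a contradiction.
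\end{IEEEproof}

\begin{remark}{\rm
Suppose that the rate is fixed in $(0,1)$. By Theorem~\ref{thm:repair}, a code over $\ff_p$ can come within a constant factor of \eqref{eq:cutset} for $h=1$ and $d=n-1$ only if $p\ge n^{\Omega(n)}$. The theorem also shows that the rate in the question of \cite{CSTW} must tend to zero, even if each helper sends $o(\log n)$ bits.}
\end{remark}

In Shamir's scheme with threshold $k$, the points $\alpha_j$ are nonzero, and a secret $a$ is shared as $(f(\alpha_j))_j$, where $f\in\cP_k$ is uniform subject to $f(0)=a$.

\begin{corollary}\label{cor:leak}
For every $R>0$ there is $c''>0$ such that the following holds for all sufficiently large $n$. Consider Shamir's scheme over a prime field with $n$ shares, threshold $k\ge Rn$, and any evaluation points. Let $1\le b\le c''\log_2n$, and let $\mu_j:F\to\{0,1\}^b$ be arbitrary maps. For any two secrets, the distributions of $(\mu_j(f(\alpha_j)))_j$ are within total variation distance $\exp(-c''n/4^b)$.
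\end{corollary}

\begin{IEEEproof}
Let $K=2^{b+3}/R$, and call a value of $\mu_j$ rare if its fiber has fewer than $p/K$ elements. Let $\mu$ be the distribution of the leakage of $n$ independent uniform symbols. Under $\mu$, each value is rare with probability at most $R/8$. By the Chernoff bound, more than $k/4$ values are rare with probability $e^{-\Omega(n)}$.

For every other leakage pattern, apply Theorem~\ref{thm:count} to its fibers, using the code of length $n+1$ that includes the point $0$, with the set $\{a\}$ at that point. Given the secret $a$, the probability of the pattern is within a factor $1\pm e^{-\Omega(n/K^2)}$ of its probability under $\mu$. So the leakage of every secret is within distance $e^{-\Omega(n/4^b)}$ of $\mu$.
\end{IEEEproof}

\begin{remark}{\rm
A well-known attack shows that the order $\log n$ cannot be improved for any prime. Write $f(0)=\sum_{j\le k}\lambda_jf(\alpha_j)$. If each of the first $k$ shares reveals which of $4k$ equal arcs contains $\lambda_jf(\alpha_j)/p$ modulo $1$, then $f(0)/p$ is located in an arc of length $1/4$. This uses $\lceil\log_2 4k\rceil$ bits per share.}
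\end{remark}

\appendices
\section{}\label{ap:list}

\begin{proposition}\label{prop:list}
Fix $\gamma\in(0,1)$, and let $n$ be sufficiently large. Let $\Gamma_1,\dots,\Gamma_n\subseteq F$ be nonempty sets of size at most $\ell=n^{\gamma/200}$. Consider the pairs of polynomials $A,B\in F[X]$, $B\ne0$, such that
$$
\deg A\le(1-\gamma)n,\qquad\deg B\le\gamma n/10,\qquad A(\alpha_j)\in B(\alpha_j)\Gamma_j\ \text{ for all }j.
$$
These pairs define at most $e^{\sqrt n}$ distinct rational functions $A/B$.
\end{proposition}

\begin{IEEEproof}
We interpolate with hidden derivatives as in \cite{BCPZZ}, but with two unknown polynomials. We then solve the resulting differential equation by power series as in \cite{Kopparty}. Put $\epsilon=\gamma/10$ and $M=\lfloor n^{1/5}\rfloor$. We write $f^{[i]}$ for the $i$th Hasse derivative.

\emph{Step 1: Choosing the monomials.} Give the variables $A_i,B_i$ weight $i$, for $i\ge0$. Consider the monomials $\mu$ of total degree $3M$ whose degree $a(\mu)$ in the variables $A_i$ is at most $M$. Let $U_W$ be the set of those with weight $w(\mu)\le W$. Call $\mu\in U_W$ \emph{bad} if $a(\mu)\le M-\epsilon M$ or $w(\mu)\le W-\epsilon M$. We show that for some $W\le3M^2$, the fraction of bad monomials in $U_W$ is at most $\epsilon/\ell$.

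Define $\xi\in(0,1)$ by $\xi^M=M^{-1/2}$. Choose a pair $(\mu,W)$ with $\mu\in U_W$, with probability proportional to $\xi^W$. Given $W$, the monomial is uniform in $U_W$. The difference $W-w(\mu)$ is geometric, and it is at least $\epsilon M$ with probability at most $M^{-\epsilon/2}$.

The monomials of degree $a$ in one family of variables have weight generating function $\Pi_a=\prod_{i=1}^a(1-\xi^i)^{-1}$. So $\pi_a=\Pr(a(\mu)=a)$ is proportional to $\Pi_a\Pi_{3M-a}$, and for $1\le a\le M$,
$$
\frac{\pi_{a-1}}{\pi_a}=\frac{1-\xi^a}{1-\xi^{3M-a+1}}\le\frac{1-\xi^M}{1-\xi^{2M}}=\frac1{1+M^{-1/2}}.
$$
Hence $\mu$ is bad with probability at most
$$
M^{-\epsilon/2}+M(1+M^{-1/2})^{-\epsilon M}\le2M^{-\epsilon/2}.
$$
Since $i\xi^i/(1-\xi^i)\le1/\ln(1/\xi)$, the same generating functions give $\E W\le(3M+1)/\ln(1/\xi)\le M^2$. By Markov's inequality, applied twice, some $W\le3M^2$ has bad fraction at most $6M^{-\epsilon/2}\le\epsilon/\ell$. Fix this $W$.

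\emph{Step 2: Interpolation.} We look for $Q=\sum_{\mu\in U_W}q_\mu(X)\mu$ with $\deg q_\mu\le\epsilon Mn$. For $j\in[n]$ and $y\in\Gamma_j$, substitute
\begin{equation}\label{eq:sub}
X=\alpha_j+T,\qquad A_i=yB_i+TZ_i+Z_{i-1}\quad(Z_{-1}=0).
\end{equation}
The result is a combination of monomials $\mu\in U_W$, written with $Z_i$ in place of $A_i$. Each factor $Z$ either comes with a factor $T$ or lowers the weight by one. So every power of $T$ in the coefficient of $\mu$ has exponent at least $a(\mu)+w(\mu)-W$. This exceeds $(1-2\epsilon)M$ unless $\mu$ is bad. For each bad $\mu$, require that its coefficient be divisible by $T^M$. Over all $j$ and $y$, these are at most $\epsilon Mn|U_W|$ homogeneous linear conditions. There are more unknowns than this, so a solution $Q\ne0$ exists.

Let $(A,B)$ be a pair as in the statement, and let $G\in\overline F[X]$ have degree at most $W$. For each $j$ we have $GA=yGB+(X-\alpha_j)Z$ for some $y\in\Gamma_j$ and some polynomial $Z$. Thus the derivatives of $GA$, $GB$ and $Z$ satisfy \eqref{eq:sub}. When we put $A_i=(GA)^{[i]}$ and $B_i=(GB)^{[i]}$ in $Q$, we obtain a polynomial with at least $(1-2\epsilon)Mn$ zeros, counted with multiplicity. Its degree is at most
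$$
\epsilon Mn+M((1-\gamma)n+W)+3M(\epsilon n+W)<(1-2\epsilon)Mn,
$$
so it is zero.

Next, substitute $A_i=\sum_{t\le i}Y_tB_{i-t}$ in $Q$. The result is nonzero, because the substitution is invertible when $B_0\ne0$. Regard it as a polynomial in the $B_i$, and let $Q_1(X,Y_0,\dots,Y_W)$ be one of its nonzero coefficients. Its degree in the $Y_i$ is at most $M$. At any point of $\overline F$ where $B\ne0$, the derivatives of $GB$ of orders $0,\dots,W$ can be prescribed arbitrarily by the choice of $G$. By the product rule, every fraction $f=A/B$ under consideration therefore satisfies
$$
Q_1[f]:=Q_1(X,f,f^{[1]},\dots,f^{[W]})=0.
$$

\emph{Step 3: Counting solutions.} Let $Q_{i+1}$ be the partial derivative of $Q_i$ with respect to the variable $Y_w$ of largest index that occurs in it. Since $M<p$, after at most $M$ steps we reach a nonzero polynomial in $X$ alone. So each $f$ has an index $i$ with $Q_i[f]=0$ and $Q_{i+1}[f]\ne0$. Write $f=A^\circ/B^\circ$ in lowest terms. Divide the fractions into at most $n^2$ classes according to $i$ and $b=\deg B^\circ$, and fix a class.

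Choose $x_0\in\overline F$ such that every $f$ in the class is regular at $x_0$ and has $S:=Q_{i+1}[f](x_0)\ne0$. Expand $f=\sum_tf_tT^t$, where now $T=X-x_0$. Let $Y_w$ be the variable of largest index in $Q_i$. For $t\ge1$, the coefficient of $T^t$ in $Q_i[f]$ is $\binom{w+t}{w}Sf_{w+t}$ plus a sum of other terms. Each of these is a polynomial of degree at most $M$ in $f_0,\dots,f_w$, multiplied by a product $\prod_ef_{w+t_e}$ with $1\le t_e<t$ and $\sum_et_e\le t$. In particular $\sum_e(2t_e-1)\le2t-2$. The binomial coefficient is nonzero when $w+t<n\le p$. By induction, for these $t$ the coefficient $f_{w+t}$ is a fixed polynomial of degree at most $(M+1)(2t-1)$ in the \emph{parameters} $f_0,\dots,f_w,1/S$.

Let $D=\lfloor(1-\gamma)n\rfloor$, and note that $D+b<n$. Impose on a polynomial $B'$ of degree at most $b$ the $b$ linear conditions that the coefficients of $T^{D+1},\dots,T^{D+b}$ in $B'f$ vanish. For a solution $B'$, let $A'$ be the truncation of $B'f$ at degree $D$. Then $A'B^\circ-A^\circ B'$ has degree at most $D+b$ and is divisible by $T^{D+b+1}$, so it is zero. Thus the solutions are exactly the scalar multiples of $B^\circ$. By Cramer's rule, after a common nonzero scaling, the coefficients of $A^\circ$ and $B^\circ$ are fixed polynomials of degree at most $n^3$ in the parameters.

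Now record which of the at most $n^2$ quantities $A^\circ(\alpha_j)-yB^\circ(\alpha_j)$, $y\in\Gamma_j$, vanish. This pattern determines $f$. Indeed, $f(\alpha_j)\in\Gamma_j$ for at least $(1-\epsilon)n>D+b$ indices, and the numerator of the difference of two fractions with the same pattern vanishes at all the corresponding points. By \cite{RBG}, $N$ polynomials of degree at most $D'$ in $e$ variables have at most $\binom{ND'+e}{e}$ zero patterns. Here $e\le W+2=O(n^{2/5})$. Hence the number of fractions is $n^{O(n^{2/5})}\le e^{\sqrt n}$.
\end{IEEEproof}

\section{}\label{ap:weyl}

The next statement is a form of Weyl differencing for polynomial rings.

\begin{proposition}\label{prop:weyl}
There is a constant $C_\nu$, depending only on $\nu$, with the following property. Let $0\le s\le\nu<p$, and let $m_0$ be a positive integer with $C_\nu m_0\le k$. Let $|E|\le m_0$, and let $\bP$ be a tuple of polynomials of degree at most $\nu$ with $P_j=0$ for $j\in E$. Suppose that $g_j$ is bounded for $j\in E$, that $g_j=\chi(P_j)\cD_su_j$ is an $s$-atom for $j\notin E$, and that $|\Lambda(g)|\ge p^{-m_0}$. Then there is a polynomial $B$, vanishing at $\alpha_j$ for all $j\in E$, such that $(B,m)$ annihilates $\bP$ above degree $s$ for every $m\ge C_\nu m_0$.
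\end{proposition}

\begin{IEEEproof}
In this proof, implied constants depend only on $\nu$. Start with $B=\prod_{j\in E}(X-\alpha_j)$ and $m=m_0$; this pair annihilates $\bP$ above degree $\nu$. Suppose that $(B,m)$ annihilates $\bP$ above degree $i>s$, with $m=O(m_0)$. We will replace $B$ by a multiple and enlarge $m$, keeping $m=O(m_0)$, so that it annihilates $\bP$ above degree $i-1$.

Let $V=V(B,m)=B\cP_{k'}$, where $k'=k-O(m_0)$. On some coset of $V$, the average of $\prod_jg_j$ has modulus at least $p^{-m_0}$. On this coset, the factors indexed by $E$ and the phase terms of degree greater than $i$ are constant. Let $V_1,\dots,V_{i-1}$ be any subspaces of $V$, and let $V_i=V$. Since $i\ge s+1$, inequality \eqref{eq:CS} removes the dual functions and gives
$$
p^{-2^im_0}\le\E_{z_t\in V_t}\,\chi\big(i!\,L_i(z_1\cdots z_i)\big)
=\Pr_{z_1,\dots,z_{i-1}}\big(L_i\text{ vanishes on }z_1\cdots z_{i-1}V\big).
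$$
Put $m'=2^im_0+1$, and for $t<i$ take $V_t=BX^{a_t}\cP_{m'}$ with $0\le a_t\le k'-m'$. The probability that one of $z_1,\dots,z_{i-1}$ is zero is less than $p^{-2^im_0}$. Hence, for every integer $a$ between $0$ and $(i-1)(k'-m')$, there is a polynomial $B_a\ne0$ of degree at most $(i-1)m'$ such that
$$
L_i(B^iB_aX^e)=0\quad\text{for }a\le e<a+k'.
$$
Choose at most $3i$ values of $a$, including the two endpoints, with consecutive gaps at most $k'/2$. Let $B'$ be the product of the corresponding $B_a$. Then $\deg B'=O(m_0)\le k'/2$ if $C_\nu$ is large enough. For each chosen $a$ we have $L_i(B^iB'X^e)=0$ for $a\le e<a+k'-\deg B'$. These intervals cover all $e$ with $0\le e\le ik-O(m_0)$. So $B^iB'$ is the required multiple of $B$.
\end{IEEEproof}

\section{}\label{ap:large}

The following construction shows that the condition $p\le n^{O(1)}$ in Theorem~\ref{thm:repair} is needed. It combines the digit construction of \cite{YB16} with the grouping of evaluation points in \cite{GJ} and the rounding of symbols in \cite{CT}.

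\begin{proposition}\label{prop:large}
For every $R'<1$ and every integer $s\ge2$ there is $C$ with the following property. If $n$ is sufficiently large, $k\le R'n$, and $p\ge n^C$ is prime, then some $(n,k)$ RS code over $\ff_p$ allows the repair of any node from the other nodes with at most $(3/s)n\log_2p$ bits.
\end{proposition}

\begin{IEEEproof}
Let $t=\lceil2/(1-R')\rceil$, $N=s^t$, $Q=\lceil p^{1/N}\rceil$, and $\theta_g=Q^{s^g}$ for $0\le g<t$. Choose $n$ evaluation points of the form $\theta_g+a$ with $0\le a<\lceil n/t\rceil$, and group them by $g$. They are distinct in $\ff_p$ if $C$ is large.

Suppose that the failed node has $\alpha_i=\theta_g+a$. Let $B$ be the annihilator polynomial of the other points in its group. For $x\in\cC$, put $y_j=w_jB(\alpha_j)x_j$. For $0\le u<s$, the polynomial $B(X)(X-a)^u$ has degree less than $n-k$, so
$$
\theta_g^uy_i=-\sum_j(\alpha_j-a)^uy_j,
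$$
where the sum is over the other groups. Multiply these equations by the monomials $\prod_{g'\ne g}\theta_{g'}^{u_{g'}}$, $0\le u_{g'}<s$. The left-hand sides become $Q^ey_i$ for $0\le e<N$. Each right-hand side is an integer combination, with coefficients of absolute sum at most $n^s$, of elements $\mu y_j$, where $\mu$ is a monomial in the $\theta_{g'}$, $g'\ne g$. For each $j$, at most $2N/s$ monomials $\mu$ occur in all.

Let helper $j$ send each $\mu y_j/p$ modulo $1$ with error at most $1/(8Qn^s)$. Then each $Q^ey_i/p$ is known modulo $1$ with error at most $1/(8Q)$. Suppose that two consistent values of $y_i$ differ by $z$, and write $\|\cdot\|$ for the distance to the nearest integer. Then $\|Q^ez/p\|\le1/(4Q)$ for all $e<N$. By induction $\|Q^ez/p\|=Q^e\|z/p\|$, so $\|z/p\|\le1/(4Q^N)<1/p$ and $z=0$. Each helper sends $(2/s)\log_2p+O_{s,t}(\log n)$ bits, which is at most $(3/s)\log_2p$ for large $C$.
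\end{IEEEproof}

\end{document}
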